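# The supersingular locus of ramified unitary Shimura varieties in arbitrary signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible components of the supersingular Rapoport–Zink space for $\mathrm{GU}(r,s)$ at a ramified odd prime with self-dual level, for every signature, and determine their dimensions and stabilizers. We also prove Pappas's flatness conjecture for this moduli problem, for every odd prime and every signature.

## 1. Introduction

Let $p$ be odd, let $E/\mathbb Q_p$ be a ramified quadratic extension, and let $\pi$ be a uniformizer with $\bar\pi=-\pi$. Let $\breve E$ be the completed maximal unramified extension of $E$, with ring of integers $\breve O$, residue field $\mathbb F$ and Frobenius $\sigma$. Fix $n=r+s\ge3$ with $1\le s\le r$.

Consider the Rapoport–Zink space of principally polarized supersingular $p$-divisible groups with $O_E$-action of signature $(r,s)$, with Pappas's wedge condition and a quasi-isogeny of height zero. Dieudonné theory attaches to it a hermitian $E$-space $(C,\langle\,,\rangle)$ of dimension $n$. Put $\breve C=C\otimes_E\breve E$ and $\tau=1\otimes\sigma$. For $\breve O$-lattices put $d(A,B)=\operatorname{length}(A+B)/A$. The points of the Rapoport–Zink space are
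$$\mathcal X=\{M\subset\breve C:\ M=M^\vee,\ \pi\tau M\subset M,\ d(M,\tau M)\le s\}.$$
See [RTW, §2] and [Tr, §3]; the argument there does not depend on $s$.

We regard $\mathcal X$ as a closed subscheme of the Witt vector affine Grassmannian. It is the perfection of the reduced Rapoport–Zink space [Zh]. It is locally perfectly of finite type, and its irreducible components are proper [RZ]. The group $J=U(C)(\mathbb Q_p)$ acts on it.

Put $m=\lfloor n/2\rfloor$ and let $\ell$ be the Witt index of $C$. There are three cases:

- *odd*: $n=2m+1$ and $\ell=m$;
- *split*: $n=2m$ and $\ell=m$; we put $\epsilon=0$;
- *nonsplit*: $n=2m$ and $\ell=m-1$; we put $\epsilon=1$.

A *vertex lattice* is a lattice $\Lambda\subset C$ with $\pi\Lambda\subset\Lambda^\vee\subset\Lambda$. Its *type* is the length of $\Lambda/\Lambda^\vee$.

### Previous results

The components of $\mathcal X$ were found for $s=1$ by Rapoport–Terstiege–Wilson [RTW], and for $(r,s)=(4,2)$ by Trentin [Tr]. Other levels were treated for $s=1$ by He–Luo–Shi [HLS] and for signature $(2,2)$ by Oki [Ok]. For odd $n$ the level is special, so the top-dimensional components are covered by the general theory of affine Deligne–Lusztig varieties; see [HZZ]. For even $n$ the level is not special, and to my knowledge even the dimension of $\mathcal X$ was unknown in general.

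Pappas [Pa, §4] conjectured that the moduli problem is flat and proved it for $s=1$. Trentin proved it for $(4,2)$. The best previous result is due to Luo [Lu], who proved it when $r>s$ and $p\ge 2s-1$.

### Results

Write $i^*=n+1-i$. A *pattern* $w$ is a set of pairwise disjoint *arcs* $(a,b)$, $1\le a<b\le n$, stable under the mirror map $(a,b)\mapsto(b^*,a^*)$. Here disjoint means having no common endpoint. We call $a$ an *opener* and $b$ a *closer*. The remaining points are *free*. We write:

- $|w|$ for the number of arcs;
- $f=f(w)$ for the number of *central* arcs $(a,a^*)$;
- $h_i$ for the number of arcs with $a\le i<b$;
- $\varphi_i=1$ if some free point lies strictly between $i$ and $i^*$, and $\varphi_i=0$ otherwise.

A pattern is *planar* if no two arcs cross and no free point lies under an arc. For odd $n$ the middle point $m+1$ is exempt from the last condition.

**Definition.** A pattern with $|w|=s$ is *good* in the following cases.

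- Odd: $w$ is planar.
- Split: $w$ is planar and $h_i\le f+\varphi_i$ for all $i\le\ell$.
- Nonsplit: either $w$ is planar, $(m,m+1)\notin w$, and $h_i\le f+1+\varphi_i$ for all $i\le \ell$; or $w$ is *exceptional*, meaning that it consists of $(m-1,m+2)$ and arcs $(a,a+1)$ with $a\ne m$.

**Theorem A.** *The $J$-orbits of irreducible components of $\mathcal X$ are in bijection with the good patterns. Let $Z$ be a component in the orbit attached to $w$.*

1. *Up to the action of $J$, $Z$ is the closure of a connected component of the smooth locus $\mathcal X^0_w$ defined by the rank conditions of §3.*
2. *For odd $n$, $\dim Z=rs/2$. For even $n$, $\dim Z=(rs+f(w))/2$ if $w$ is planar, and $\dim Z=(rs-1)/2$ if $w$ is exceptional.*
3. *The orbit maps $J$-equivariantly onto the set of vertex lattices of type $2\ell$ if $(\ell,\ell^*)\in w$, and of type $0$ otherwise. This map is two-to-one if $C$ is nonsplit and $m$ is a closer. In all other cases it is bijective.*

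**Corollary.** *Let $n$ be even. Then*
$$\dim\mathcal X=\frac{s(r+1)}2-\epsilon .$$
*The dimensions of the components are exactly the numbers $(rs+e)/2$ with $e\equiv s \pmod 2$ and $-\epsilon\le e\le s-2\epsilon$, where $e=-\epsilon$ is omitted if $r=s$.*

By uniformization [RZ, Thm. 6.30], these dimension statements hold for the supersingular locus of the Shimura variety.

For example, take $(r,s)=(4,2)$. In the split case the good patterns are $\{(2,5),(3,4)\}$ and $\{(1,2),(5,6)\}$, of dimensions $5$ and $4$. In the nonsplit case they are $\{(1,2),(5,6)\}$ and $\{(2,3),(4,5)\}$. Both have dimension $4$, and the second gives two components per lattice. This recovers the list in [Tr].

**Theorem B.** *Let $\Bbbk$ be a field of characteristic $\ne2$, let $X$ be the generic symmetric $n\times n$ matrix, and let $2s\le n$. The ideal of $\Bbbk[X]$ generated by the entries of $X^2$, the non-leading coefficients of the characteristic polynomial, and the $(s+1)$-minors is radical. If $n=2s$, the minors are redundant.*

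*Consequently, Pappas's wedge local model is flat with reduced special fibre, for every odd $p$ and every signature.*

### Method

We first cut $\mathcal X$ by semi-infinite orbits, as in [GHKR] and [XZ], and then by link patterns of square-zero matrices, as in [Me]. The difficulty is to decide which pieces are dense in components. A piece that is maximal in one semi-infinite orbit can lie in the closure of a larger piece from another.

We resolve this with a semicontinuous invariant $k(M)$. Purity of Newton strata, used in the manner of [dJO] and [Ta], gives a sharp lower bound for the dimension of every component of each locus $k(M)\le k$. The good patterns are those that attain the bound.

The proof of Theorem B is independent of this. It adapts Donkin's use of good filtrations [Do]. Luo [Lu, §1] mentions, without details, an alternative strategy for the conjecture through invariant theory.

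## 2. Notation

In §§2–6 schemes are perfect unless stated otherwise, and points take values in algebraically closed extensions of $\mathbb F$.

After scaling the form by a unit in the odd case, choose a basis $e_1,\dots,e_n$ of $\breve C$ with $\langle e_i,e_j\rangle=\delta_{j,i^*}$. We choose it fixed by $\tau$, except that in the nonsplit case $\tau$ exchanges $e_m$ and $e_{m+1}$. In that case let $z\in J$ be the linear map exchanging $e_m$ and $e_{m+1}$. Otherwise put $z=1$. Let $M_0=\bigoplus\breve Oe_i$, and let $F_i$ be the span of $e_1,\dots,e_i$.

Let $G$ be the loop group of $U(C)$, with $\sigma(g)=\tau g\tau^{-1}$. It acts transitively on self-dual lattices. Let $K$ be the stabilizer of $M_0$. Every $g\in G$ has $\det g\equiv\pm1\pmod\pi$. Let $G^+$ be the subgroup where the sign is $+1$.

For self-dual $M$, the space $M/\pi M$ carries a nondegenerate symmetric form $(\,,)$. A lattice $L$ is *modular* if $L^\vee=\pi L$; this requires $n$ even. The modular lattices $L\supset M$ correspond to the Lagrangians $\pi L/\pi M$ of $M/\pi M$. The self-dual lattices in $L$ correspond to the Lagrangians of the symplectic space $L/\pi L$.

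**Lemma 1.** *For even $n$ there is a sign function on modular lattices with*
$$\operatorname{sgn}(gL)=(\det g\bmod\pi)\operatorname{sgn}L,\qquad \operatorname{sgn}(\tau L)=(-1)^\epsilon\operatorname{sgn}L .$$
*If $L,L'$ contain a common self-dual lattice, then $\operatorname{sgn}L\cdot\operatorname{sgn}L'=(-1)^{d(L,L')}$.*

*Proof.* The group $G$ is transitive on modular lattices. Their stabilizers lie in $G^+$, because symplectic matrices have determinant $1$. So the first formula defines a sign function. The lattice $L_0=M_0+\pi^{-1}(M_0\cap F_m)$ satisfies $\tau L_0=zL_0$, which gives the second formula. The last assertion is the usual description of the two families of Lagrangians in a quadratic space. ∎

## 3. Decomposition by patterns

For a lattice $M$ put $M_{ij}=(M\cap F_j)/(M\cap F_i)$. A pair $(M,M')$ of self-dual lattices *has pattern $w$* if
$$d_{ij}:=d(M_{ij},M'_{ij})=\#\{(a,b)\in w:\ i<a<b\le j\}\qquad(0\le i<j\le n).$$
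Then $M$ and $M'$ have the same graded pieces, and $(M',M)$ also has pattern $w$.

Let $\mathcal O_w$ be the set of self-dual $M'$ with $\pi M'\subset M_0$ such that $(M_0,M')$ has pattern $w$. Put
$$\delta(w)=\#\{(\text{arc},\ \text{free point under it})\}+\#\{\text{crossing pairs of arcs that are not mirror images}\}.$$
Here the middle point is counted as a free point.

**Lemma 2.** *Every self-dual $M'$ with $\pi M'\subset M_0$ and with the same graded pieces as $M_0$ lies in some $\mathcal O_w$. Each $\mathcal O_w$ is nonempty, smooth and irreducible. With $t=|w|$,*
$$2\dim\mathcal O_w=t(n-t)+f(w)-\delta(w).\tag{1}$$
*In the nonsplit case, if $(m,m+1)\notin w$, then $z\mathcal O_w=\mathcal O_{zw}$, where $zw$ is obtained by exchanging $m$ and $m+1$.*

*Proof.* Put $V=M_0/\pi M_0$. Since $\breve O/\pi^2=\mathbb F[\pi]/\pi^2$, we have $\pi^{-1}M_0/\pi M_0=\pi^{-1}V\oplus V$. The condition on graded pieces says that $M'/\pi M_0$ is the graph $\{\pi^{-1}Xv+v\}$ of a strictly upper triangular matrix $X$. The graph defines a self-dual $\breve O$-lattice exactly when $X^2=0$ and $X$ is self-adjoint. Moreover $d_{ij}$ is the rank of $X$ on the subquotient with basis $e_{i+1},\dots,e_j$.

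By Gaussian elimination these ranks are those of a unique partial permutation matrix. Its nonzero rows are the jumps of $\operatorname{im}X$ along the flag, and its zero columns are the jumps of $\ker X$. Since $\operatorname{im}X\subset\ker X$, its entries form disjoint arcs. Self-adjointness makes them a pattern. The jumps of $\ker X/\operatorname{im}X$ are the free points.

We now induct on $n$, the cases $n=0,1$ being trivial. Let $X'$ be the operator induced on $V'=\langle e_2,\dots,e_{n-1}\rangle$, and let $w'$ be its pattern, with $t'$ arcs. Then
$$Xe_n=v+ce_1,\qquad Xx=X'x+(v,x)e_1\quad(x\in V'),$$
for some $v\in V'$ and scalar $c$. Given $X'^2=0$, the equation $X^2=0$ means $X'v=0$ and $(v,v)=0$.

Let $\bar v$ be the class of $v$ in $Q=\ker X'/\operatorname{im}X'$. This is a quadratic space of dimension $q=n-2-2t'$, with a self-dual flag indexed by the free points of $w'$. There are three possibilities.

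- We have $v=X'y$ and $c=(v,y)$. Then $1$ and $n$ are free. The fibre over $X'$ has dimension $t'$, and $\delta$ is unchanged.
- We have $v=X'y$ and $c\ne(v,y)$. Then $(1,n)\in w$. The fibre has dimension $t'+1$, and $\delta$ increases by $q$.
- The vector $\bar v\neq0$ first appears in the flag at the free point $u$. Then $u\ne u^*$, and the new arcs are $(u,n)$ and $(1,u^*)$. Let $b$ be the number of free points of $w$ to the right of $u$. The isotropy of $\bar v$ is automatic if $u<u^*$, and it determines the $u^*$-coordinate if $u>u^*$. In both cases $\bar v$ has $q-1-b$ parameters, so the fibre has dimension $t'+q-b$. An arc of $w'$ over $u$ or $u^*$ loses that free point and gains a crossing. Hence $\delta$ increases by $2b$.

All relevant ranks are constant on $\mathcal O_{w'}$. So $\mathcal O_w\to\mathcal O_{w'}$ is a locally trivial fibration whose fibre is a product of copies of $\mathbb A^1$ and $\mathbb G_m$. Formula (1) follows in each case by substitution.

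The last assertion follows from the same induction. The element $z$ changes the flag of $Q$ only if $m$ and $m+1$ are free in $w'$. It then exchanges the two isotropic lines of the middle plane, and so exchanges the cases $u=m$ and $u=m+1$. ∎

Call $w$ *relevant* if $|w|\le s$ and, in the nonsplit case, $(m,m+1)\notin w$. Outside the nonsplit case put $zw=w$.

Let $P\subset J$ be the stabilizer of the rational flag $F_1\subset\dots\subset F_\ell$. Let $\mathbf N\subset G$ be the loop group of its unipotent radical, and put $\mathbf N_0=\mathbf N\cap K$. Let $A\cong\mathbb Z^\ell$ be the group of diagonal elements of $J$ that scale $e_1,\dots,e_\ell$ by powers of $\pi$ and fix the $e_i$ with $\ell<i<\ell^*$. For relevant $w$ put
$$\mathcal X_w^0=\{M\in\mathcal X\cap\mathbf NM_0:\ (M,\tau M)\text{ has pattern }w\}.$$
A *$w$-piece* is a connected component of some $a\mathcal X^0_w$ with $a\in A$.

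**Proposition 3.** *The pieces partition $\mathcal X$. For each relevant $w$, the $w$-pieces exist, are smooth of dimension $\dim\mathcal O_w$, and are permuted transitively by $\mathbf N^\sigma A$.*

*As $u$ runs over the elements of $\mathbf N$ with $uM_0$ in a fixed component of $\mathcal X_w^0$, the element $u^{-1}\sigma(u)$ runs over all of $\tilde{\mathcal O}_w=\{g\in\mathbf N:gM_0\in\mathcal O_w\}$.*

*Proof.* In the nonsplit case we first show that, for $M\in\mathcal X$, the middle lattice $M'=M_{m-1,m+1}$ is $\breve Oe_m+\breve Oe_{m+1}$. Otherwise $M'$ contains $\pi^{-j}x$ with $j\ge1$ and $x$ primitive in the latter lattice. Modulo $\pi$ the vector $x$ is isotropic, so it is a multiple of $e_m$ or of $e_{m+1}$. Hence $\langle x,\tau x\rangle$ is a unit. This contradicts $\pi\tau M'\subset M'=M'^\vee$.

In all cases the Iwasawa decomposition now gives $\mathcal X\subset\bigsqcup_a a\mathbf NM_0$. By Lemma 2 the sets $a\mathcal X_w^0$ partition $\mathcal X$, and
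$$\mathcal X^0_w=\{u\in\mathbf N: u^{-1}\sigma(u)\in\tilde{\mathcal O}_w\}/\mathbf N_0 .$$

Choose an $A$-conjugate $\mathbf N_1$ of $\mathbf N_0$ containing $\mathbf N_0$ and $\tilde{\mathcal O}_w$. By Lang's theorem every such $u$ lies in $\mathbf N^\sigma\mathbf N_1$. Let $\bar{\mathbf N}$ be the quotient of $\mathbf N_1$ by a congruence subgroup contained in $\mathbf N_0$. Its Lang map is a finite étale Galois cover with group $\bar{\mathbf N}^\sigma$.

The image of $\tilde{\mathcal O}_w$ in $\bar{\mathbf N}$ is smooth and irreducible. So the components of its preimage are smooth, map onto it, and are permuted transitively by $\mathbf N_1^\sigma$. Dividing by the connected group $\mathbf N_0$ gives the result. ∎

## 4. A semicontinuous invariant

In this section $n$ is even. For $M\in\mathcal X$ put
$$V=M/\pi M,\qquad U_\pm=\pi(M+\tau^{\pm1}M)/\pi M .$$
The subspaces $U_\pm$ are isotropic. With $M^+=M+\tau M$ we have $U_+^\perp/U_+=(M^+)^\vee/\pi M^+$. The same holds for $U_-$ and $\tau^{-1}M^+$. So $\tau$ induces a $\sigma$-linear isometry $\psi:U_-^\perp/U_-\to U_+^\perp/U_+$. Define
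$$k(M)=\min\{d(L,\tau L):\ L\supset M+\tau M\text{ modular}\}.$$

Passing from $L$ to the images of $\pi L$ and $\pi\tau^{-1}L$ in $V$ identifies these lattices with *matched pairs*. These are pairs of Lagrangians $\mathcal L_\pm\supset U_\pm$ with $\psi(\mathcal L_-/U_-)=\mathcal L_+/U_+$. The number $d(L,\tau L)=m-\dim(\mathcal L_+\cap\mathcal L_-)$ is the rank of the pairing $\mathcal L_+\times\mathcal L_-$. With Lemma 1 this gives
$$k(M)\equiv\epsilon\pmod 2,\qquad k(M)\ge\operatorname{rank}(U_+\times U_-).\tag{2}$$
The set $\mathcal X^k=\{M:k(M)\le k\}$ is closed, since Lagrangians form a proper variety.

For relevant $w$, let $k(w)$ be the largest integer congruent to $\epsilon$ modulo $2$ that is at most
$$\kappa(w)=\min_{0\le i\le\ell}\,(|w|-h_i+\varphi_i).$$

**Proposition 4.** *On every $w$-piece, $k(M)\le k(w)$.*

*Proof.* We first prove a claim about arbitrary data $(V,U_\pm,\psi)$, with $\dim U_\pm^\perp/U_\pm=2q>0$: *there is a matched pair with $\dim(\mathcal L_+\cap\mathcal L_-)\ge q-1$.*

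This is a closed condition on the data. The data form a fibre bundle over the irreducible variety of pairs $(U_+,U_-)$. So we may assume that $U_+\times U_-$ is a perfect pairing. Then both spaces $U_\pm^\perp/U_\pm$ are identified with $V'=(U_+\oplus U_-)^\perp$, and $\psi$ is the Frobenius of a quadratic space over $\mathbb F_p$. That space has an isotropic subspace of dimension $q-1$. Extend it to a Lagrangian $\mathcal L'$ of $V'$, and take $\mathcal L_-=U_-+\mathcal L'$ and $\mathcal L_+=U_++\psi\mathcal L'$. This proves the claim.

Now fix $i\le\ell$. Let $o,c,x$ be the numbers of openers, closers and free points in $[1,i]$, so that $h_i=o-c$. Let $W\subset V$ be the image of $M\cap F_i$. It is isotropic of dimension $o+c+x$.

Since $F_i$ is $\tau$-stable, the description of jumps in Lemma 2 gives, for both signs,
$$\dim (W\cap U_\pm)=o,\qquad \dim (W\cap U_\pm^\perp)=o+x .$$
Let $W_\pm$ be the image of $W\cap U_\pm^\perp$ in $U_\pm^\perp/U_\pm$. Then $W_+$ is the image of $(M^+)^\vee\cap F_i$, and similarly for $W_-$. Hence $\psi W_-=W_+$.

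Let $\bar U_\pm$ be the image of $U_\pm\cap W^\perp$ in $\bar V=W^\perp/W$. Both $\bar U_\pm^\perp/\bar U_\pm$ and $W_\pm^\perp/W_\pm$ equal
$$(W^\perp\cap U_\pm^\perp)\big/\big((W\cap U_\pm^\perp)+(W^\perp\cap U_\pm)\big).$$
So $\psi$ induces data on $\bar V$ with $q=m-|w|-x$, and $q>0$ exactly when $\varphi_i=1$. By the claim there is a matched pair $\bar{\mathcal L}_\pm$ in $\bar V$ whose intersection has dimension at least $q-\varphi_i$.

Let $\tilde{\mathcal L}_\pm$ be the preimage of $\bar{\mathcal L}_\pm$ in $W^\perp\cap U_\pm^\perp$. Then $\mathcal L_\pm=U_\pm+\tilde{\mathcal L}_\pm$ is a matched pair in $V$. The pairs $(y_+,y_-)\in\tilde{\mathcal L}_+\times\tilde{\mathcal L}_-$ with equal images in $\bar V$ form a space of dimension at least $2(o+x)+q-\varphi_i$. The difference $y_+-y_-$ lies in $W$. Therefore
$$\dim(\mathcal L_+\cap\mathcal L_-)\ge o+x-c+q-\varphi_i=m-|w|+h_i-\varphi_i .$$
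Thus $k(M)\le\kappa(w)$, and the parity in (2) finishes the proof. ∎

For $k\equiv\epsilon \pmod 2$ put
$$D(k)=\tfrac12\big(s(r+1)-k-\epsilon\big).$$

**Lemma 5.** *For relevant $w$ we have $k(w)\le s$ and $\dim\mathcal O_w\le D(k(w))$. Equality holds in the second inequality if and only if $w$ or $zw$ is good.*

*For good $w$, $k(w)=s-f-\epsilon$ if $w$ is planar, and $k(w)=s$ if $w$ is exceptional.*

*Proof.* Put $t=|w|$ and $k=k(w)$. If $t=0$, then $k=\epsilon$ and $D(k)>0=\dim\mathcal O_w$. Let $t\ge1$. Some $h_i$ with $i\le\ell$ is positive, so $k\le\kappa\le t$. By (1),
$$2\big(D(k)-\dim\mathcal O_w\big)=\big[s(n-s+1)-t(n-t+1)\big]+\big[t-f+\delta-k-\epsilon\big].$$
The first bracket is nonnegative and vanishes only for $t=s$. Call the second bracket $\Delta$.

Write $h_m=f+2c$, so that $c$ counts the crossing mirror pairs. Then $w$ is planar if and only if $c=\delta=0$. Note that $t-f$ is even.

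In the split case, taking $i=m$ gives $k\le t-f-2c$. So $\Delta\ge0$. Equality holds exactly when $w$ is planar and $\kappa\ge t-f$, which is the stated condition on the $h_i$.

In the nonsplit case, replace $w$ by $zw$ if necessary so that $m$ is not an opener. This changes neither $k$ nor $\dim\mathcal O_w$, and good patterns already have this property. There are four subcases.

- *$m$ is a closer.* Then $h_{m-1}=f+2c+1$ and $\varphi_{m-1}=0$, so $k+1\le t-f-2c$. Hence $\Delta\ge0$, with equality exactly when $w$ is planar and $\kappa\ge t-f-1$.
- *$m$ is free and $h_m=0$.* Then $f=0$ and $t$ is even, so $k+1\le t$. The conclusion is the same.
- *$m$ is free and $h_m=1$.* Then $f=1$ and $\delta\ge2$, so $\Delta\ge0$. Equality means that $\delta=2$ and all $h_i\le1$. This is the exceptional shape.
- *$m$ is free and $h_m\ge2$.* Then $\delta\ge4$, while $i=m-1$ gives $k+1\le t-f+2$. So $\Delta>0$. ∎

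**Lemma 6.** *If $w$ is good, every $w$-piece contains a point with $k(M)=k(w)$.*

*Proof.* By (2) and Proposition 4, it suffices to find a point where $U_+\times U_-$ has rank at least $k(w)-1$.

Write $M=uM_0$ and $g=u^{-1}\sigma(u)$. Then $u^{-1}$ carries $(\tau^{-1}M,M,\tau M)$ to $(\tau^{-1}g^{-1}M_0,M_0,gM_0)$. Both $gM_0$ and $g^{-1}M_0$ lie in $\mathcal O_w$. By Proposition 3 we may multiply $g$ on both sides by $\mathbf N_0$ and stay in the same piece.

The group $\mathbf N_0$ reduces onto the upper unitriangular subgroup of $SO(M_0/\pi M_0)$. By the Bruhat decomposition, this subgroup is transitive on the isotropic subspaces with given jumps. Let $U_w$ be the span of the $e_a$ with $a$ an opener. We can therefore arrange
$$U_+=bU_w,\qquad U_-=zU_w$$
for any upper unitriangular isometry $b$.

We build $b$ from orthogonal blocks $\langle e_c,e_y,e_{y^*},e_{c^*}\rangle$, where $c\le\ell$ is a closer and $c<y<c^*$.

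- If $y$ is an opener, take $e_y\mapsto e_y+e_c$ and $e_{c^*}\mapsto e_{c^*}-e_{y^*}$. This block contributes rank $2$.
- If $y$ is free, take a unitriangular isometry with $e_{c^*}\mapsto e_{c^*}+e_y+e_{y^*}-e_c$. This block contributes rank $1$.

In the interval $(i,\ell]$, the number of closers minus the number of openers is $h_i-h_\ell$. We use this to match the closers in $[1,\ell]$ greedily with distinct later points of $[1,\ell]$. Put $a=(s-f)/2$.

*Split case.* Here $h_i-h_\ell\le\varphi_i$. So each of the $a$ closers can be matched with an opener or with the last free point. The rank is at least $2a-1=k(w)-1$.

*Nonsplit case, $m$ a closer.* Again $h_i-h_\ell\le\varphi_i$. The $a-1$ closers in $[1,\ell]$ give rank at least $2a-3$. The middle plane adds $1$, since $e_{m+1}\in U_w$ and $e_m\in zU_w$. The total is at least $2a-2=k(w)-1$.

*Nonsplit planar case, $m$ free.* Here $h_i-h_\ell\le2$, so all but at most two closers can be matched with openers. If two closers $c<c'$ remain, use the block with $y=c'^*$. The rank is at least $2a-2=k(w)-1$.

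*Exceptional case.* All closers can be matched with openers, which gives rank $s-1=k(w)-1$. ∎

## 5. The lower bound

**Proposition 7.** *For odd $n$, every irreducible component of $\mathcal X$ has dimension at least $rs/2$. For even $n$, and $0\le k\le s$ with $k\equiv\epsilon\pmod2$, every irreducible component of $\mathcal X^k$ has dimension at least $D(k)$.*

We use the purity theorem [Va, Main Theorem B], which strengthens [dJO]: the Newton strata of an $F$-crystal over a reduced $\mathbb F_p$-scheme $S$ are affine over $S$. In particular, on a perfect variety the complement of the generic stratum is empty or of pure codimension one.

*Proof.* For odd $n$ put $k=s$ and $\mathcal X^k=\mathcal X$. Let $K_c\subset K$ be the congruence subgroup modulo $\pi^c$. For a bounded set $\Omega\subset G$ that is the preimage of a constructible subset of $G/K_c$, put
$$\dim\Omega=\dim\Omega/K_c-\dim K/K_c .$$
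This is invariant under left and right translation, since $G$ is unimodular.

Let $\mathcal A$ be the closed set of $g\in G^+$ such that:

- $\pi gM_0\subset M_0$ and $d(M_0,gM_0)\le s$;
- for even $n$, some modular $L\supset M_0+gM_0$ satisfies $d(L,g\tau L)\le k$.

If $g=y^{-1}\sigma(y)$, then $g\tau=y^{-1}\tau y$. So $yM_0\in\mathcal X^k$ if and only if $y^{-1}\sigma(y)\in\mathcal A$.

**Step 1. The set $\mathcal A$ is equidimensional. Its dimension is $rs$ for odd $n$, and $\frac12s(r+1)+\frac12k(n-k-1)$ for even $n$.**

For odd $n$, choose an isotropic $s$-plane in $M_0/\pi M_0$. It defines a lattice $M^+\supset M_0$. Then choose $gM_0$ as a Lagrangian of the symplectic space $M^+/(M^+)^\vee$. This is a birational parametrization of the possible lattices $gM_0$ by an irreducible variety of dimension $rs$.

For even $n$, consider the space $\mathcal I$ of pairs $(g,L)$ as above. It is a tower of fibrations, given by the following successive choices.

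1. A modular lattice $L\supset M_0$. There are two irreducible families, of dimension $m(m-1)/2$.
2. A self-dual $M'\subset L$ with $d(M_0,M')\le s$. This is an irreducible Schubert variety of dimension $s(m-s)+s(s+1)/2=s(r+1)/2$.
3. A modular $L'\supset M'$ with $d(L,L')\le k$ and $d(L,L')\equiv k\pmod2$. This is an irreducible Schubert variety of dimension $k(m-k)+k(k-1)/2=k(n-k-1)/2$.
4. An element $g$ with $gM_0=M'$ and $g\tau L=L'$. These form a coset of a connected group of dimension $-m(m-1)/2$.

By Lemma 1, the parity condition in the third choice says that $g\in G^+$. So $\mathcal I$ has two irreducible components, each of the claimed dimension. It remains to find, in each, a point isolated in its fibre over $\mathcal A$.

Take $d(M_0,M')=s$. Let $U\subset\mathcal L$ and $\mathcal L'$ be the images of $\pi M_0$, $\pi L$ and $\pi L'$ in $M'/\pi M'$. Since $k\le s$, we can choose $L'$ with $d(L,L')=k$ and $(\mathcal L\cap\mathcal L')+U=\mathcal L$.

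The fibre over $g$ is the perfection of the scheme of Lagrangians $\mathcal L_1\supset U$ for which the pairing $\mathcal L_1\times\mathcal L_1'$ has rank at most $k$. Here $\mathcal L_1\mapsto\mathcal L'_1$ is induced by $g\tau$. It factors through Frobenius, so its differential is zero. A tangent vector at $\mathcal L$ is therefore an alternating form on $\mathcal L/U$ whose pullback to $\mathcal L\cap\mathcal L'$ vanishes. By our choice such a form is zero. So the point is isolated.

**Step 2. Strict chains of Newton polygons on $\mathcal A$ have length at most $\lambda$, where $\lambda=rs/2$ for odd $n$ and $\lambda=\frac12k(n-k-1)+\frac12(k+\epsilon)$ for even $n$.**

Normalize $v(\pi)=1$ and order the slopes of $g\tau$ decreasingly. The polygon is concave and symmetric, joins $(0,0)$ to $(n,0)$, and has integral break points. Apply Mazur's inequality to $M_0$ for odd $n$, and to $L$ for even $n$. It shows that the height at $i\le m$ is at most $\min(i,k)$.

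For even $n$, a break point $(m,j)$ must have $j\equiv\epsilon\pmod2$. Indeed, $\breve C$ is then the sum of its isotropic parts $C_+$ and $C_-$ of positive and negative slopes. Take a modular lattice $L_1$ that is a sum of lattices in $C_+$ and $C_-$. Then $g\tau L_1=\gamma L_1$, where $\gamma\in G$ preserves $C_\pm$ and $v(\det\gamma|_{C_+})=j$. So $\det\gamma\equiv(-1)^j$, and Lemma 1 gives the parity of $j$.

A polygon is thus determined by the integer points $(i,j)$ on or below it with $1\le i\le m$ and $j\ge1$, where for even $n$ and $i=m$ we keep only $j\equiv\epsilon$. Exactly $\lambda$ such points satisfy $j\le\min(i,k)$. This proves Step 2.

The bound to be proved is $\dim\mathcal A-\lambda$. Let $Z$ be a component of $\mathcal X^k$, with preimage $\tilde Z\subset G$. Choose a closed point $y_0M_0\in Z$ on no other component, and put $g_0=y_0^{-1}\sigma(y_0)$. Since $\tilde Z$ is bounded, there are $c_0,c\ge1$ such that for all $y\in\tilde Z$,
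$$y^{-1}K_{c_0}y\subset K,\qquad \sigma(y)K_c\,\sigma(y)^{-1}\subset K_{c_0}.$$

The group $K_c$ is an iterated extension of vector groups. So $\mathcal A\to\mathcal A/K_c$ has a section through $g_0$ over an affine open set. Apply purity repeatedly to the $F$-crystal $\pi g\tau$ on this section. By Step 2, we obtain an irreducible closed subset $S\ni g_0$ of the section, of codimension at most $\lambda$, on which all slopes of $g\tau$ are zero.

**Step 3. The generic point of $S$ has the form $y^{-1}\sigma(y)$ with $y\in\tilde Z$.**

This is clear if $S$ is a point. Otherwise choose a rank one valuation ring $R$, with algebraically closed fraction field, dominating the local ring of $S$ at $g_0$. Let $g\in G(R)$ be the resulting point. Over the fraction field, $g$ has zero Newton point and trivial Kottwitz invariant $\det g\bmod\pi$. By Kottwitz's classification, $g=y^{-1}\sigma(y)$ for some $y\in G(\operatorname{Frac}R)$.

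We claim that $y\in G(R)$. Use a basis of $C$ and expand matrix entries as $\sum[a_i]\pi^i$. We have $\sigma^j(y)=yg_j$ with $g_j=g\,\sigma(g)\cdots\sigma^{j-1}(g)$. The coefficients of $g_j$ lie in $R$. Its $\pi$-adic denominators are bounded independently of $j$, because $g_j=y^{-1}\sigma^j(y)$.

Each coefficient of $yg_j$ is therefore a fixed polynomial in $p$-power roots of finitely many coefficients of $y$ and $g_j$. So it is bounded independently of $j$. But it is the $p^j$-th power of the corresponding coefficient of $y$. Hence that coefficient lies in $R$, proving the claim.

The specialization of $y$ differs from $y_0$ by an element of $J$, so we may assume it equals $y_0$. Then $yM_0\in\mathcal X^k$ specializes to $y_0M_0$, and hence lies in $Z$.

**Step 4. Conclusion.**

Consider the map $\tilde Z\to\mathcal A/K_c$ given by $y\mapsto y^{-1}\sigma(y)$. By Step 3, its image has dimension at least $\dim(\mathcal A/K_c)-\lambda$. The fibre through $y$ contains
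$$\{\gamma\in K_{c_0}:\ \gamma^{-1}\sigma(\gamma)\in\sigma(y)K_c\,\sigma(y)^{-1}\}\cdot y .$$
The Lang map is finite étale on the finite-dimensional quotients of $K_{c_0}$. So this set has dimension $\dim K_c$. Adding the dimensions of image and fibres gives $\dim Z=\dim\tilde Z\ge\dim\mathcal A-\lambda$. ∎

## 6. Proof of Theorem A

### Which pieces give components

Every component $Z$ is the closure of the piece containing its generic point. Let $w$ be the pattern of that piece.

For odd $n$ we have $\delta(w)\ge f(w)$, with equality exactly for planar $w$. By (1), every piece has dimension at most $rs/2$, with equality exactly for good $w$. By Proposition 7, the components are precisely the closures of the pieces with good pattern.

Let $n$ be even. By Proposition 4, $Z$ is a component of $\mathcal X^{k(w)}$. By Proposition 7 and Lemma 5, $\dim Z=D(k(w))$, and $w$ or $zw$ is good.

Conversely, let $Y$ be a piece with good pattern $w'$, contained in the component $Z$. Since $Z\subset\mathcal X^{k(w)}$, Lemma 6 gives $k(w')\le k(w)$. Hence
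$$\dim Z=D(k(w))\le D(k(w'))=\dim Y,$$
and $Z=\bar Y$.

So each component has a good pattern as its *label*, namely $w$ or $zw$, and every good pattern occurs. By Proposition 3, the group $P$, which contains $z$, is transitive on the components with a given label. Formula (1) gives their dimensions.

### The label is $J$-invariant

The label is defined using the rational flag $F_1\subset\dots\subset F_\ell$. We must show that it does not depend on this flag. Any two maximal rational isotropic flags are joined by a chain in which one member changes at each step. So suppose that only $F_i$ changes, and with it $F_{n-i}$. At the generic point of $Z$, the ranks $d_{ab}$ that involve only the other rational members are unchanged.

A good pattern is determined by its closers in $[1,m]$. Indeed, each such closer is joined to the nearest unused point on its left. The central arcs start at the last remaining points, with $m$ omitted in the exceptional case. That case occurs exactly when $C$ is nonsplit, $s$ is odd, and $m$ is not a closer.

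The number of closers in $[1,j]$ is $d_{0j}$. In the nonsplit case, good patterns satisfy $d_{0m}=d_{0,m+1}$.

Suppose $i<\ell$. The closers in $[1,m]$ outside $\{i,i+1\}$ are unchanged, and so is the number of closers in $\{i,i+1\}$. If this number is one, the closer is $i+1$ exactly when $(i,i+1)$ is an arc. That means $d_{i-1,i+1}=1$, which is an unchanged condition.

Suppose $i=\ell$. The closers below $\ell$ are unchanged. So are the number of closers in $[\ell,\ell^*]$ and the number $\rho=d_{\ell-1,\ell^*}$ of arcs inside this interval.

- If $\rho=0$, the closers in $[\ell,\ell^*]$ form an initial segment of it.
- If $\rho=1$, the arc is $(\ell,\ell^*)$ and the other points of the interval are free.
- If $\rho=2$, then $C$ is nonsplit and the arcs are $(m-1,m)$ and $(m+1,m+2)$.

In every case the label is unchanged. This proves the bijection and parts 1 and 2.

### Stabilizers

Let $H\subset J$ be the stabilizer of $Z$. It is compact, because $Z$ is bounded. Since $P$ is transitive on the orbit of $Z$, we have $J=PH$.

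We use a known consequence of the Deligne–Lusztig reduction method: every irreducible component of an affine Deligne–Lusztig variety in the affine flag variety has a parahoric stabilizer in $J$. See [ZZ, §3.1], which rests on [He, Thm. 4.8], and [HZZ, §3]. The preimage of $Z$ in the affine flag variety of $G^+$ is a flag bundle over $Z$, and it is the closure of such a component. So $H$ contains an Iwahori subgroup.

After translating $Z$, we have $H=I\mathcal W_HI$, where $I$ is a standard Iwahori subgroup and $\mathcal W_H$ is a finite subgroup of the Iwahori–Weyl group $\mathcal W$ of $J$. The group $\mathcal W$ acts on the apartment $\mathbb R^\ell$ through $\mathbb Z^\ell\rtimes\mathcal W_0$, where $\mathcal W_0=\{\pm1\}^\ell\rtimes S_\ell$. The kernel of this action is trivial in the split case. It has order two otherwise, and is generated by $-1$ in the odd case and by $z$ in the nonsplit case.

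By the Iwasawa decomposition, $J=PH$ means that $\mathcal W_H$ maps onto $\mathcal W_0$. Its fixed point therefore lies in $\mathbb Z^\ell$ or in $(\frac12+\mathbb Z)^\ell$. This point corresponds to a vertex lattice $\Lambda$ of type $0$ or $2\ell$.

Let $J_\Lambda$ be the stabilizer of $\Lambda$. Then $H=J_\Lambda$ in the split case. The same holds in the odd case, because $-1\in H$. In the nonsplit case, $H$ is $J_\Lambda$ or its index two subgroup $J_\Lambda\cap G^+$.

- If $m$ is a closer, then $zw\ne w$. So $z\notin H$ and the index is two.
- If $m$ is free, then $zw=w$. So $zZ\in\mathbf N^\sigma Z$ by the proof of Proposition 3. Hence $H$ contains an element of determinant $-1$, and $H=J_\Lambda$.

It remains to find the type of $\Lambda$. Let $C'\subset C$ be the rational subspace defined by $e_\ell,\dots,e_{\ell^*}$. It has Witt index one. The lattice $\Lambda'=\Lambda\cap C'$ has type $0$ or $2$, according as $\Lambda$ has type $0$ or $2\ell$. It is the only vertex lattice of $C'$ fixed by $H\cap U(C')$.

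Let $M$ be the generic point of $Z$ and put $M'=M_{\ell-1,\ell^*}$, so that $d(M',\tau M')=\rho$. Any vertex lattice of $C'$ canonically determined by $M'$ is fixed by $H\cap U(C')$, and so equals $\Lambda'$.

If $\rho=0$, then $M'$ itself is such a lattice, of type $0$. For $\rho=1,2$ let $M_0'$ be the standard lattice of $\breve C'$, and put
$$\Lambda_1=M'_0+\breve O\pi^{-1}e_\ell,\qquad \Lambda_2=\langle\pi^{-1}e_\ell,\,e_m,\,e_{m+1},\,\pi e_{\ell^*}\rangle .$$
Apply the proof of Proposition 3 to $C'$. The set $\tilde{\mathcal O}$ for the pattern of $M'$ stabilizes $\Lambda_\rho$. By Lang's theorem, after a rational translation we have $M'=uM'_0$ with $u\Lambda_\rho=\Lambda_\rho$.

If $\rho=1$, it follows that $M'+\tau M'=\Lambda_1$. This lattice has type $2$.

If $\rho=2$, then $M'$ and $\tau M'$ are at distance $1$ from $\Lambda_2$ and at distance $2$ from each other. So $\Lambda_2$ lies in the modular lattice $L=M'+\tau M'$, with colength $2$. The sublattices $L\cap\tau^{\pm1}L$ generate $L$, and they are proper by Lemma 1. Hence $\tau^{-1}L\cap L\cap\tau L=\Lambda_2$. This lattice has type $0$.

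Thus $\Lambda$ has type $2\ell$ exactly when $\rho=1$, that is, when $(\ell,\ell^*)\in w$. Since $J$ is transitive on vertex lattices of a given type, part 3 follows. ∎

### Proof of the Corollary

Call $(a,a+1)$ a short arc. We describe patterns by their left halves.

In the split case with $f\ge1$, take free points, then short arcs, then $f$ central openers. This pattern is good. A good pattern with $f=0$ needs a free point, so $r>s$. When $r>s$, short arcs followed by free points give one.

In the nonsplit case, a good planar pattern has $f\le s-2$. Each such $f\equiv s\pmod2$ is realized by free points, then $f$ central openers, then short arcs. Exceptional patterns exist exactly when $s$ is odd and $r>s$. ∎

## 7. Proof of Theorem B

We may assume that $\Bbbk$ is algebraically closed. Write $\chi_i$, $i\ge1$, for the non-leading coefficients of the characteristic polynomial.

Let $Y$ be a generic $n\times s$ matrix and $B$ a generic symmetric $s\times s$ matrix. Put $S=\Bbbk[Y]$ and $R=\Bbbk[B]$, and let $R_+\subset R$ be the irrelevant ideal. The group $GL_s$ acts by $Y\mapsto Yg$ and $B\mapsto g^tBg$. The map $R\to S$ given by $B\mapsto Y^tY$ is equivariant. We use three published results.

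**(a)** The map $X\mapsto YY^t$ identifies $\Bbbk[X]/((s+1)\text{-minors})$ with $S^{O_s}$ [dCP, §5].

**(b)** The algebra $(S\otimes R)^{O_s}$ is generated by the $\chi_i(B)$ and the entries of $YB^jY^t$, $j\ge0$. This is a case of Zubkov's theorem [Lo, Cor. 1], by which the invariants of a quiver with orthogonal groups at its vertices are generated by the $\chi_i$ of closed paths in the double quiver. Take a vertex with group $O_s$ and a symmetric loop, joined by $n$ arrows to a vertex with group $O_1$. The group $O_1$ acts in the same way as $\pm1\in O_s$.

**(c)** The $GL_s$-modules $S$ and $R$ have good filtrations, that is, filtrations by dual Weyl modules. This is the Cauchy formula for $S$, and [Bo, §3] for $R$. The class of such modules is closed under extensions, tensor products, and quotients by submodules in the class. Its members have no higher cohomology [Ja, II.4].

The variety $GL_s/O_s$ is affine, with coordinate ring $R[1/\det B]$. This ring is a union of determinant twists of $R$. So every module $Q$ with a good filtration satisfies
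$$H^1(O_s,Q)=H^1\big(GL_s,\ Q\otimes R[1/\det B]\big)=0.\tag{3}$$

**Step 1. The ring $T=S/R_+S$ is a reduced complete intersection.**

Its points are the matrices $Y$ with isotropic image. Those of rank $t$ form a set of dimension $t(n-t)-t(t+1)/2+st$. Since $2s\le n$, this is strictly increasing for $t\le s$. For $t=s$ it equals $ns-s(s+1)/2$. So the $s(s+1)/2$ equations form a regular sequence, and the matrices of rank $s$ are dense.

At such a matrix the differential of $Y\mapsto Y^tY$ is surjective, because $2\ne0$. Thus $T$ is Cohen–Macaulay and generically reduced, hence reduced.

**Step 2. The map $(S\otimes R_+)^{O_s}\to(R_+S)^{O_s}$ is surjective.**

By regularity, $R_+^jS/R_+^{j+1}S\cong T\otimes R_j$ equivariantly. So $(R_+S)_d$ is filtered by the modules $T_{d-2j}\otimes R_j$ with $j\ge1$. By (c) and induction on $d$, every $T_d$ has a good filtration.

Filter $R_+S$ by the submodules $R_+^cS$, $c\ge1$. Filter $S\otimes R_+$ by the submodules $\sum_{j\ge1}R_+^{\max(c-j,0)}S\otimes R_j$. These filtrations are finite in each degree. On graded pieces, multiplication becomes
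$$\bigoplus_{1\le j\le c}T\otimes R_{c-j}\otimes R_j\longrightarrow T\otimes R_c .$$
This map is an isomorphism on the summand $j=c$. So its kernel is isomorphic to the sum of the other summands. Hence the kernel of $S\otimes R_+\to R_+S$ has a good filtration, and (3) gives the surjectivity.

**Step 3. The ideal is radical.**

By (b), $(S\otimes R_+)^{O_s}$ is the ideal of $(S\otimes R)^{O_s}$ generated by the $\chi_i(B)$ and the entries of $YB^jY^t$ with $j\ge1$. Substituting $B=Y^tY$ turns these into the $\chi_i(X)$ and the entries of $X^{j+1}$.

By Step 2, the kernel of $S^{O_s}\to T$ is therefore generated by the $\chi_i(X)$ and the entries of $X^2$. By (a), the quotient of $\Bbbk[X]$ by the ideal of the theorem embeds in the reduced ring $T$. So the ideal is radical.

Suppose $n=2s$. Modulo $X^2$ and the $\chi_i(X)$, the matrix $1+uX$ has determinant $1$ and inverse $1-uX$, where $u$ is a variable. By Jacobi's identity, each $(s+1)$-minor of $1+uX$ is, up to sign, an $(s-1)$-minor of $1-uX$. Comparing coefficients of $u^{s+1}$ shows that the $(s+1)$-minors of $X$ vanish.

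**Step 4. Flatness.**

This is Pappas's reduction [Pa, §4.16], which we recall. The stabilizer of the self-dual lattice acts on the special fibre of the wedge local model with a unique closed orbit, which is a point. That point has an open neighbourhood defined by the ideal above. So the special fibre is reduced.

The special fibre has dimension $rs$. It is irreducible if $r>s$, and it has two components exchanged by $O_n$ if $r=s$. The flat closure of the generic fibre meets it in an invariant closed subset of dimension $rs$, which must be everything. Since the special fibre is reduced, the model and the flat closure have the same special fibre as schemes. By Nakayama's lemma they are equal. ∎

By the local model diagram, the Rapoport–Zink space and the corresponding integral model of the Shimura variety are flat as well.
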